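\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\QH}{\mathrm{QH}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\OC}{\mathcal{OC}}

\title{Unit Vector Flows via Lagrangian Floer Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of Jain asserts that every bridgeless graph has a flow whose values are unit vectors in $\R^3$. We prove this conjecture. On a cubic graph, such flows are the intersection points of two monotone Lagrangians in a product of $2$-spheres, one built from the vertices and the other from the edges. The piece attached to a vertex is a rigid triple of vectors, a linear version of the tripod in Horton's symplectic instanton homology. We show that a nowhere-zero complex flow, which exists by linear algebra, determines weights for holomorphic disks that make the Floer cohomology of the pair nonzero. The same argument produces flows twisted by arbitrary area-preserving maps of the sphere, and a sharp exponential lower bound on the number of unit vector flows when all of them are rigid.
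\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A flow on an oriented graph assigns to each edge an element of an abelian group, in such a way that the incoming and outgoing values at each vertex have the same sum. Every flow vanishes on a bridge. Since the work of Tutte \cite{tutte}, a central question has been how small a set of nonzero values suffices for all bridgeless graphs. For integer flows, Seymour \cite{seymour} showed that $\{\pm1,\dots,\pm5\}$ is enough, and Tutte conjectured that $\pm 5$ is not needed.

Jain proposed a geometric version of this question, recorded in \cite{devos}. The {\bf unit vector flow conjecture}, or {\bf $S^2$-flow conjecture}, says that every bridgeless graph has a flow with values in the unit sphere $S^2\subset\R^3$. Three is the smallest possible dimension, since a cubic graph has a flow of unit vectors in $\R^2$ only if it is bipartite \cite{thomassen}.

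The general results that we know of come from covers by even subgraphs. If $d$ even subgraphs cover every edge equally often, then their Eulerian orientations are the coordinates of a flow of constant length in $\R^d$. This proves the conjecture for $3$-edge-colorable cubic graphs. Together with a theorem of Bermond, Jackson and Jaeger \cite{bjj}, it gives unit vector flows in $\R^7$ for all bridgeless graphs. See \cite{mmrt} for more on flows in higher dimensions.

We approach the conjecture through an idea from low-dimensional topology. To define his symplectic instanton homology, Horton \cite{horton} places a trivalent vertex, or tripod, in each handlebody of a Heegaard splitting, and requires the three meridians to have traceless holonomy in $\SU(2)$. The traceless matrices in $\SU(2)$ form a $2$-sphere, and the triples of them with product $1$ form a single free orbit of $\SO(3)$. This rigidity removes the singularities of the moduli spaces. The representations of the fundamental group, not taken up to conjugation, then become the intersection points of two smooth monotone Lagrangians.

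The linearized vertex equation $x_1+x_2+x_3=0$ in $(S^2)^3$ has the same rigidity, and it is the conservation law for a unit vector flow. We therefore put a tripod at every vertex of a cubic graph. The product of the tripods is a monotone Lagrangian $L_V$, the edges define a second one $L_E$, and $L_V\cap L_E$ is the set of unit vector flows. With the usual complex coefficients the Floer cohomology of a tripod is zero, so we weight the holomorphic curves. Give the three spheres at a vertex the weights $\varphi_1^{-2},\varphi_2^{-2},\varphi_3^{-2}$. It turns out that the Floer cohomology of the tripod can be made nonzero when
\[
\varphi_1+\varphi_2+\varphi_3=0.
\]
Thus the weights we need are supplied by a nowhere-zero flow with values in $\C$, and every bridgeless graph has one. This leads to our main result.

\begin{thm}\label{thm:main}
Every finite bridgeless graph has a flow with values in the unit sphere $S^2\subset\R^3$.
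\end{thm}

Because Floer cohomology is invariant under Hamiltonian isotopy, the solutions survive large deformations of the equations.

\begin{thm}\label{thm:twisted}
Let $G$ be an oriented bridgeless cubic graph with $2k$ vertices. For each edge $e$, let $g_e$ be a diffeomorphism of $S^2$ preserving the area form. Then there are unit vectors $x_e$ such that, at every vertex $v$,
\[
\sum_{e\text{ leaving }v}x_e=\sum_{e\text{ entering }v}g_e(x_e).
\]
For almost every choice of rotations $g_e\in\SO(3)$, there are at least $2^k$ solutions.
\end{thm}

We can also count untwisted flows. Call a unit vector flow $x$ {\bf rigid} if every $\R^3$-valued flow $y$ with $y_e\perp x_e$ for all $e$ has the form $y_e=\xi\times x_e$ for a single $\xi\in\R^3$.

\begin{thm}\label{thm:count}
Let $G$ be a bridgeless cubic graph with $2k$ vertices, all of whose unit vector flows are rigid. Then $G$ has at least $2^{k-1}$ unit vector flows up to rotation. This bound is attained for every $k\geq1$.
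\end{thm}

Several of our tools are due to others. The Lagrangian $\SO(3)\subset(S^2)^3$ was studied by J.~Smith \cite{smith}. The two techniques we use to compute its Floer cohomology, invariant divisors and a finite symmetry, are his; we give the computation in full because we need it for all weights. Weights of this kind, also called $B$-fields, were applied to non-displaceability by Cho \cite{cho}. The principle that two Lagrangians must meet if they detect the same one-dimensional summand of quantum cohomology goes back to Entov and Polterovich \cite{ep} and to Biran and Cornea \cite{bc1}; see also \cite{fooo,sheridan}. Floer theory was applied to cubic graphs by Kronheimer and Mrowka \cite{km}, whose gauge-theoretic invariant concerns three mutually orthogonal lines at each vertex. The new point here is that a complex flow on the graph makes the Floer theories of all the vertices and edges compatible.

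The properties of monotone Floer theory that we use without proof are stated as (A1)--(A7) in the Appendix.

\section{Lagrangians from Cubic Graphs}

\subsection{Flows}

Graphs are finite, and may have loops and multiple edges. Write $V$, $E$ and $H$ for the sets of vertices, edges and half-edges of a graph $G$. For $a\in H$, let $\bar a$ be the other half of the same edge, and let $H_v$ be the set of half-edges at $v$. A {\bf flow} with values in a vector space is a function $x$ on $H$ such that
\begin{equation}\label{eq:flow}
x_{\bar a}=-x_a\quad(a\in H),\qquad\qquad\sum_{a\in H_v}x_a=0\quad(v\in V).
\end{equation}
Orienting the edges recovers the usual definition. A {\bf unit vector flow} is an $\R^3$-valued flow with all $x_a\in S^2$.

\begin{lem}\label{lem:complex}
A bridgeless graph has a complex flow $\varphi$ with $\varphi_a\neq0$ for all $a$.
\end{lem}

\begin{proof}
Every edge lies on a cycle, so each functional $\varphi\mapsto\varphi_a$ is nonzero on the space of complex flows. A complex vector space is not a finite union of hyperplanes.
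\end{proof}

\begin{lem}\label{lem:cubic}
If every bridgeless cubic graph has a unit vector flow, then so does every bridgeless graph.
\end{lem}

\begin{proof}
Let $G$ be bridgeless, and discard its isolated vertices. Each remaining vertex has degree $d\geq2$. Replace it with a cycle of length $d$, attaching one of its half-edges to each vertex of the cycle. The resulting graph $G'$ is cubic. Each of its edges lies on a cycle, because a cycle of $G$ can be completed to a cycle of $G'$ by arcs of the new cycles. So $G'$ has a unit vector flow. Summing the conservation laws over each new cycle shows that the restriction to the original edges is a flow on $G$.
\end{proof}

\subsection{The Tripod Lagrangian}

Give $S^2=\C P^1$ its round area form and its complex structure, and give $(S^2)^m$ the product structures. Let $S_i\in H_2((S^2)^m;\Z)$ be the class of the $i$-th factor, and let $h_1,\dots,h_m$ be the dual basis of $H^2$. The classes $S_i$ have equal area and $c_1(S_i)=2$, so the product is monotone.

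In this subsection $X=(S^2)^3$, and $\{i,j,l\}=\{1,2,3\}$. The {\bf tripod Lagrangian} is
\[
T=\{(x_1,x_2,x_3)\in X\mid x_1+x_2+x_3=0\}.
\]

\begin{prop}\label{prop:tripod}
$T$ is a Lagrangian submanifold on which $\SO(3)$ acts simply transitively. The symplectomorphism $\sigma$ of $X$ that cyclically permutes the factors preserves $T$, together with its orientation and each of its spin structures.
\end{prop}

\begin{proof}
Three unit vectors with sum zero have pairwise inner products $-\tfrac12$. Any two such ordered triples differ by a unique rotation. The sum $x_1+x_2+x_3$ is, up to sign, the moment map of the diagonal action of $\SO(3)$. An orbit in its zero set is isotropic, and $T$ has dimension three, so $T$ is Lagrangian. The map $\sigma|_T$ commutes with $\SO(3)$. It is therefore a right translation of $T\cong\SO(3)$, and so is isotopic to the identity.
\end{proof}

We fix an orientation and a spin structure on $T$. To describe the disks with boundary on $T$, we use the three complex hypersurfaces
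\[
D_i=\{x_j=x_l\}\subset X,\qquad D=D_1\cup D_2\cup D_3.
\]
They are disjoint from $T$, and $D_i$ is Poincar\'e dual to $h_j+h_l$.

\begin{prop}\label{prop:classes}
The group $H_2(X,T;\Z)$ has a basis $\beta_1,\beta_2,\beta_3$, permuted cyclically by $\sigma$, in which the coordinates of a class $\beta$ are the intersection numbers $\beta\cdot D_i$. We have $S_i=\beta_j+\beta_l$. Each $\beta_i$ has Maslov index $2$, and $T$ is monotone.
\end{prop}

\begin{proof}
The group $\mathrm{PGL}_2(\C)$ acts simply transitively on the space $X\setminus D$ of ordered triples of distinct points. The tripod is an orbit of its maximal compact subgroup, so $T\hookrightarrow X\setminus D$ is a homotopy equivalence. By duality,
\[
H_2(X,T;\Z)\cong H_2(X,X\setminus D;\Z)\cong H^4(D;\Z)\cong\Z^3.
\]
The last isomorphism holds because the $4$-manifolds $D_i$ meet one another only in the small diagonal, which has dimension two. The composite is given by the three intersection numbers.

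Since $S_i\cdot D_i=0$ and $S_i\cdot D_j=S_i\cdot D_l=1$, we have $S_i=\beta_j+\beta_l$. Hence $2\beta_i=S_j+S_l-S_i$. It follows that $\beta_i$ has half the Maslov index and half the area of a sphere factor.
\end{proof}

\subsection{Flows as Lagrangian Intersections}

To an edge we associate the antidiagonal
\[
A=\{(x,-x)\}\subset S^2\times S^2.
\]
It is a Lagrangian sphere, since the antipodal map reverses the area form. Its class is $\pm(S_1-S_2)$, so $H_2(S^2\times S^2,A;\Z)$ is infinite cyclic, generated by the common image of $S_1$ and $S_2$. Thus $A$ is monotone, with minimal Maslov number $4$.

Let $G$ be a cubic graph, and put $X_G=(S^2)^H$. Grouping the factors by vertices and by edges, respectively, gives two monotone Lagrangians
\[
L_V=\prod_{v\in V}T\subset X_G,\qquad\qquad L_E=\prod_{e\in E}A\subset X_G.
\]
Both are oriented and spin.

\begin{prop}\label{prop:intersection}
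$L_V\cap L_E$ is the set of unit vector flows on $G$. If all of these flows are rigid, then the intersection is clean and consists of finitely many free $\SO(3)$-orbits.
\end{prop}

\begin{proof}
The first statement is \eqref{eq:flow}. The action on $L_V$ is free by Proposition \ref{prop:tripod}. In particular the moment map at each vertex is a submersion along $T$, so the tangent spaces of $T$ are cut out by the linearized equation. Hence $T_xL_V\cap T_xL_E$ consists of the $\R^3$-valued flows $y$ with $y_a\perp x_a$ for all $a$. Rigidity says that this is the tangent space to the orbit of $x$. The orbit is then a clean component of the intersection, and there are finitely many components by compactness.
\end{proof}

\section{Weighted Lagrangians}

In this section $X=(S^2)^m$, and Lagrangians are closed, connected, monotone, oriented and spin.

\subsection{Weights and Quantum Cohomology}

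A {\bf weight} on $X$ is a homomorphism $q:H_2(X;\Z)\to\C^\times$. Counting each holomorphic sphere with the weight of its class gives the quantum cohomology ring
\[
\QH(X;q)=\C[h_1,\dots,h_m]\big/\big(h_i^2-q(S_i)\big).
\]
A {\bf weight} on a Lagrangian $L$ is a homomorphism $w:H_2(X,L;\Z)\to\C^\times$. It {\bf lies over} its pullback $q$ to $H_2(X;\Z)$. Counting disks with these weights gives the Floer cohomology ring $\HF(L,w)$ and the unital closed--open homomorphism
\[
\CO:\QH(X;q)\longrightarrow\HF(L,w).
\]

For $\varphi\in(\C^\times)^m$, define a weight $q_\varphi$ and a nonzero element $e_\varphi\in\QH(X;q_\varphi)$ by
\[
q_\varphi(S_i)=\varphi_i^{-2},\qquad\qquad e_\varphi=\prod_{i=1}^m\frac{1+\varphi_ih_i}{2}.
\]
Then $h_ie_\varphi=\varphi_i^{-1}e_\varphi$. Consequently $e_\varphi$ is an idempotent, and
\begin{equation}\label{eq:character}
c\,e_\varphi=\chi_\varphi(c)\,e_\varphi\qquad\text{for all }c\in\QH(X;q_\varphi),
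\end{equation}
where $\chi_\varphi$ is the ring homomorphism to $\C$ with $\chi_\varphi(h_i)=\varphi_i^{-1}$.

\begin{defn}
A weighted Lagrangian $(L,w)$ is {\bf supported at} $\varphi$ if $w$ lies over $q_\varphi$ and $\CO(e_\varphi)\neq0$.
\end{defn}

\subsection{An Intersection Criterion}

The following is the form of the principle from \cite{ep,bc1,fooo,sheridan} that we need. A subscript on $\CO$ or $\OC$ indicates the Lagrangian.

\begin{prop}\label{prop:criterion}
Suppose that $(L_0,w_0)$ and $(L_1,w_1)$ are both supported at $\varphi$. Then their Floer cohomology $\HF(L_0,L_1)$ is defined, and
\[
\big(\dim\HF(L_0,L_1)\big)^2\geq\dim\big(\CO_1(e_\varphi)\cdot\HF(L_1,w_1)\big)>0.
\]
\end{prop}

\begin{proof}
By (A3), $\CO_i(c_1)$ is the disk potential of $(L_i,w_i)$ times the unit. Multiplying by $\CO_i(e_\varphi)\neq0$ and using \eqref{eq:character}, we see that both potentials equal $\chi_\varphi(c_1)$. So $\HF(L_0,L_1)$ is defined.

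The pairing in (A5) is perfect and $\CO_0(e_\varphi)\neq0$. Hence there is a homogeneous $y\in\HF(L_0,w_0)$ with $\langle y,\CO_0(e_\varphi)\rangle\neq0$. Put $c=\OC_0(y)$. Then
\[
0\neq\int_Xc\,e_\varphi=\chi_\varphi(c)\int_Xe_\varphi,
\]
so $\chi_\varphi(c)\neq0$.

Let $I\subset\HF(L_1,w_1)$ be the image of the product map from $\HF(L_0,L_1)\otimes\HF(L_1,L_0)$. By (A6), $I$ is an ideal containing $\CO_1(c)$. It therefore contains
\[
\CO_1(c)\,\CO_1(e_\varphi)=\chi_\varphi(c)\,\CO_1(e_\varphi),
\]
and hence all of $\CO_1(e_\varphi)\cdot\HF(L_1,w_1)$. Finally, $\dim I\leq(\dim\HF(L_0,L_1))^2$, because the two factors of the tensor product have the same dimension.
\end{proof}

\section{Floer Cohomology of Vertices and Edges}

We now find points at which $T$ and $A$ are supported. By Proposition \ref{prop:classes}, a weight on $T$ is a point $w=(w_1,w_2,w_3)\in(\C^\times)^3$, where $w_i=w(\beta_i)$. It lies over the weight $q$ with
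\begin{equation}\label{eq:q}
q(S_i)=w_jw_l.
\end{equation}
Here again $\{i,j,l\}=\{1,2,3\}$. We will not need to determine the sign of any holomorphic disk.

\subsection{Disk Invariants of the Tripod}

For a class $\beta$ of Maslov index $2$, let $n_\beta\in\Z$ be the signed count of holomorphic disks in the class $\beta$ whose boundary passes through a generic point of $T$.

\begin{lem}\label{lem:disks}
There is an integer $n$ such that $n_{\beta_1}=n_{\beta_2}=n_{\beta_3}=n$. For every other class of Maslov index $2$ we have $n_\beta=0$.
\end{lem}

\begin{proof}
Use the product complex structure. A holomorphic disk with boundary on $T$ is not contained in any $D_i$, so its three intersection numbers $\beta\cdot D_i$ are nonnegative. If its Maslov index is $2$, they sum to $1$, and its class is one of the $\beta_i$. By (A3), the other counts vanish. The three remaining counts are equal because $\sigma$ permutes the $\beta_i$ and preserves the orientation and spin structure of $T$.
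\end{proof}

\begin{lem}\label{lem:relations}
For every weight $w$ on $T$,
\begin{equation}\label{eq:CO}
\CO(h_i)=\frac n2\,(w_j+w_l-w_i)\cdot1.
\end{equation}
If $\HF(T,w)\neq0$, then $w$ is a common zero of the three polynomials
\[
R_i=n^2(w_j+w_l-w_i)^2-4w_jw_l.
\]
\end{lem}

\begin{proof}
Apply the divisor formula (A3) to $D_i$. By Lemma \ref{lem:disks} it gives $\CO(h_j+h_l)=nw_i\cdot1$. Solving these three linear equations gives \eqref{eq:CO}. By \eqref{eq:q}, the relation $h_i^2=w_jw_l$ holds in quantum cohomology. Since $\CO$ is a unital ring homomorphism, $R_i(w)\cdot1=0$ in $\HF(T,w)$.
\end{proof}

\subsection{The Floer Differential of the Tripod}

Lemma \ref{lem:relations} restricts the weights for which the Floer cohomology can be nonzero. We next use the symmetry $\sigma$ to show that there are many such weights. Let
\[
\Lambda=\C[H_2(X,T;\Z)]=\C[w_1^{\pm1},w_2^{\pm1},w_3^{\pm1}],
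\]
graded by Maslov index. Thus $\Lambda_{2r}$ consists of the homogeneous Laurent polynomials of degree $r$.

\begin{lem}\label{lem:P}
There is a $\sigma$-invariant element $P\in\Lambda_4$ such that $\HF(T,w)$ has dimension $2$ if $P(w)=0$, and is zero otherwise.
\end{lem}

\begin{proof}
Choose a Morse function on $T\cong\R P^3$ with one critical point $z_r$ of each index $r=0,1,2,3$. Orient them so that the Morse differential sends $z_1$ to $2z_2$; it kills the other generators. For degree reasons, the differential of the pearl complex (A1) has the form
\[
dz_0=0,\qquad dz_1=2z_2+az_0,\qquad dz_2=bz_1,\qquad dz_3=cz_2+pz_0,
\]
with $a,b,c\in\Lambda_2$ and $p\in\Lambda_4$. The equation $d^2z_1=0$ gives $b=0$. Put
\[
z_3'=z_3-\tfrac12cz_1,\qquad\qquad P=p-\tfrac12ac.
\]
The elements $z_0,z_1,dz_1,z_3'$ form a basis over $\Lambda$. The middle two span an acyclic summand, and $dz_3'=Pz_0$. Specializing at $w$ gives the statement about dimensions.

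In the spectral sequence of (A1), the first page is $(H^0(T;\C)\oplus H^3(T;\C))\otimes\Lambda$, and its differential vanishes for degree reasons. The differential on the second page is multiplication by $P$ from $H^3$ to $H^0$. The spectral sequence is natural under $\sigma$, which acts trivially on $H^*(T;\C)$ by Proposition \ref{prop:tripod}. Hence $\sigma(P)=P$.
\end{proof}

\begin{thm}\label{thm:tripod}
We have $n=\pm1$. The group $\HF(T,w)$ has dimension $2$ if
\[
Q(w):=w_1^2+w_2^2+w_3^2-2(w_1w_2+w_2w_3+w_3w_1)
\]
vanishes, and is zero otherwise.
\end{thm}

\begin{proof}
The units of $\Lambda$ are the nonzero multiples of monomials. A $\sigma$-invariant monomial is a power of $w_1w_2w_3$, so its degree is divisible by three. Since $P$ is $\sigma$-invariant and homogeneous of degree two, it is not a unit. Its zero set $Z\subset(\C^\times)^3$ is therefore a closed algebraic subset of dimension at least two.

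By Lemmas \ref{lem:relations} and \ref{lem:P}, each $R_i$ vanishes on $Z$. A direct calculation gives
\[
R_i-R_j=4(n^2-1)\,w_l\,(w_j-w_i).
\]
If $n^2\neq1$, then $Z$ lies in the curve $w_1=w_2=w_3$, which is impossible. So $n^2=1$, and then $R_1=R_2=R_3=Q$.

The quadratic form $Q$ is nondegenerate, so its zero set in $(\C^\times)^3$ is an irreducible surface. This surface contains the closed set $Z$ of dimension at least two, and hence equals $Z$.
\end{proof}

\subsection{Supports}

The conic $Q=0$ is parametrized by the squares of three numbers with sum zero. This is how flows enter the argument.

\begin{prop}\label{prop:vertex}
Let $\varphi\in(\C^\times)^3$ satisfy $\varphi_1+\varphi_2+\varphi_3=0$. Then there is a weight $w$ on $T$, lying over $q_\varphi$, such that $\dim\HF(T,w)=2$ and $\CO(e_\varphi)=1$.
\end{prop}

\begin{proof}
Take
\[
w_i=-\frac{n\,\varphi_i^2}{\varphi_1\varphi_2\varphi_3}.
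\]
Since $n^2=1$, we have $w_jw_l=\varphi_i^{-2}$, so $w$ lies over $q_\varphi$. From $\varphi_i^2=(\varphi_j+\varphi_l)^2$ we obtain
\[
\frac n2\,(w_j+w_l-w_i)=\frac{\varphi_i^2-\varphi_j^2-\varphi_l^2}{2\varphi_1\varphi_2\varphi_3}=\frac1{\varphi_i}.
\]
Hence $Q(w)=R_i(w)=4\varphi_i^{-2}-4\varphi_i^{-2}=0$, and $\HF(T,w)$ has dimension $2$ by Theorem \ref{thm:tripod}. By \eqref{eq:CO}, $\CO(h_i)=\varphi_i^{-1}\cdot1$. So $\CO$ sends each factor $\frac12(1+\varphi_ih_i)$ of $e_\varphi$ to $1$.
\end{proof}

\begin{prop}\label{prop:edge}
Let $\varphi\in(\C^\times)^2$ satisfy $\varphi_1+\varphi_2=0$. Then there is a weight on $A$ for which $A$ is supported at $\varphi$.
\end{prop}

\begin{proof}
Since $q_\varphi(S_1)=q_\varphi(S_2)$, the weight $q_\varphi$ descends to a weight $w$ on $A$. Use a Morse function on $A$ with two critical points. Both have even index, so the pearl differential vanishes and $\HF(A,w)=H^0(A;\C)\oplus H^2(A;\C)$.

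There are no classes of Maslov index $2$. By (A2), $\CO$ therefore agrees with restriction to $A$ on classes of degree two. Thus $\CO(h_1)=-\CO(h_2)=u$ is a nonzero element of $H^2(A;\C)$. The two factors of $e_\varphi$ are idempotents, and both are sent to $\frac12(1+\varphi_1u)$. So
\[
\CO(e_\varphi)=\tfrac12(1+\varphi_1u),
\]
which is nonzero because $1$ and $u$ are linearly independent.
\end{proof}

\section{Existence of Unit Vector Flows}

\subsection{The Floer Cohomology of a Graph}

All three theorems of the Introduction rest on the following estimate.

\begin{thm}\label{thm:floer}
Let $G$ be a bridgeless cubic graph with $2k$ vertices. There are weights on $L_E$ and $L_V$, lying over the same weight on $X_G$, for which $\HF(L_E,L_V)$ is defined and
\[
\dim\HF(L_E,L_V)\geq2^k.
\]
\end{thm}

\begin{proof}
Choose a nowhere-zero complex flow $\varphi\in(\C^\times)^H$ by Lemma \ref{lem:complex}. The weight $q_\varphi$ and the idempotent $e_\varphi$ are products over the half-edges, so they can be factored either by vertices or by edges.

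At each vertex, the three values of $\varphi$ sum to zero. Give the corresponding tripod the weight from Proposition \ref{prop:vertex}, and give $L_V$ the product weight $w_V$. By the K\"unneth formula (A4),
\[
\dim\HF(L_V,w_V)=2^{2k},\qquad\qquad\CO_V(e_\varphi)=1.
\]

On each edge, the two values of $\varphi$ sum to zero. Give the corresponding antidiagonal the weight from Proposition \ref{prop:edge}, and give $L_E$ the product weight. By (A4), $\CO_E(e_\varphi)$ is a tensor product of nonzero vectors, and so is nonzero.

Both Lagrangians are therefore supported at $\varphi$. Proposition \ref{prop:criterion}, with $L_0=L_E$ and $L_1=L_V$, gives $(\dim\HF(L_E,L_V))^2\geq2^{2k}$.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:cubic} we may assume that the graph is cubic. Disjoint Lagrangians have zero Floer cohomology by (A7), so Theorem \ref{thm:floer} shows that $L_V\cap L_E\neq\varnothing$. By Proposition \ref{prop:intersection}, a point of this intersection is a unit vector flow.
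\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twisted}]
For each edge $e$, list its initial half-edge first, and put
\[
L_E^g=\prod_{e\in E}\{(x,-g_e(x))\mid x\in S^2\}.
\]
The solutions of the twisted equations are the points of $L_V\cap L_E^g$. Every diffeomorphism of $S^2$ preserving the area form is Hamiltonian. The Lagrangian $L_E^g$ is obtained from $L_E$ by applying $g_e^{-1}$ to the initial factor of each edge, so it is Hamiltonian isotopic to $L_E$. By Theorem \ref{thm:floer} and (A7), it meets $L_V$, and it does so in at least $2^k$ points if the intersection is transverse.

The map $\SO(3)\times S^2\to S^2\times S^2$ given by $(g,x)\mapsto(x,-gx)$ is a submersion. By Sard's theorem, $L_E^g$ is transverse to $L_V$ for almost every $g\in\SO(3)^E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
By Proposition \ref{prop:intersection}, the intersection $L_V\cap L_E$ is clean, and it consists of one copy of $\R P^3$ for each flow up to rotation. There are two complex local systems of rank one on $\R P^3$, and their cohomologies have dimensions $2$ and $0$. If there are $N$ flows up to rotation, then (A7) and Theorem \ref{thm:floer} give $2N\geq2^k$. Example \ref{ex:sharp} below shows that equality can hold.
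\end{proof}

\section{Examples}

\begin{exmp}\label{ex:sharp}
The $\theta$-graph has two vertices, and its unit vector flows form a single copy of $T$. They are rigid, so the bound in Theorem \ref{thm:count} is attained for $k=1$.

Now replace a vertex of a cubic graph by a triangle, which increases $k$ by one. A unit vector flow on the new graph restricts to one on the old graph. Conversely, the three values of an old flow at the vertex are the sides of a unit equilateral triangle in $\R^3$. Extending the flow over the new edges amounts to choosing a point at distance one from the three corners. There are exactly two such points, the apexes of the two regular tetrahedra on the triangle.

In each case the three new vectors are linearly independent. So a first-order deformation that vanishes on the old edges vanishes on the new ones, and extensions of rigid flows are rigid. By induction, we obtain for each $k$ a graph with $2k$ vertices and exactly $2^{k-1}$ flows up to rotation, all of them rigid.
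\end{exmp}

The graph with $k=2$ in this family is $K_4$. Its flows are regular tetrahedra and so span $\R^3$. This confirms that $\R^3$ cannot be replaced by $\R^2$ in Theorem \ref{thm:main}.

\begin{exmp}
Let $G$ be a connected loopless plane graph. Its dual is bridgeless, and a flow on the dual is the same as the differences, along the edges of $G$, of a function on the vertices of $G$. Theorem \ref{thm:main} thus gives a map from the vertices of $G$ to $\R^3$ that sends adjacent vertices to points at distance one. This also follows from the four color theorem, by sending the colors to the corners of a regular tetrahedron. Our proof does not use that theorem.
\end{exmp}

\appendix

\section{Monotone Floer Theory with Weights}

Here we state the standard results used above. Throughout, $X$ is a product of $2$-spheres of equal area, and Lagrangians are closed, connected, monotone, oriented and spin. All cohomology groups are finite-dimensional, $\Z/2$-graded complex vector spaces.

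\subsection{Weights}

A weight $q$ is a class in $H^2(X;\C^\times)$, and a weight $w$ lying over it is a lift to $H^2(X,L;\C^\times)$. Fix a $\C^\times$-valued cocycle $B$ representing $q$. For each weighted Lagrangian, choose a $1$-cochain $\vartheta$ on $L$ with $\delta\vartheta=B|_L$, such that $(B,\vartheta)$ represents $w$. A curve $u$ with Lagrangian boundary conditions is counted with the factor $B(u)\vartheta(\partial u)^{-1}$, as in \cite{cho}. When $B=1$, this is the holonomy of a rank one local system.

The pearl complex and its module structure are constructed over the group ring in \cite{bc1,bc2,smith}, which covers all weights. Some of the other references below are written for $B=1$. Their proofs apply to any $B$, for the following reason. Each identity is obtained by counting the ends of one-dimensional moduli spaces. The factor above is constant on each connected component of a moduli space, and it is multiplicative under breaking and bubbling. The moduli spaces and their orientations do not depend on $B$, and monotonicity makes every sum finite.

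\subsection{A Single Lagrangian}

\begin{itemize}
\item[(A1)] (Pearl complex \cite{oh,bc1,bc2,smith}.) Let $\Lambda=\C[H_2(X,L;\Z)]$, graded by Maslov index, and let $C^*$ be the Morse cochain complex of a Morse function on $L$. There is a $\Lambda$-linear differential $d=d_0+d_1+\cdots$ on $C^*\otimes\Lambda$, where $d_0$ is the Morse differential and
\[
d_r(C^s)\subset C^{s+1-2r}\otimes\Lambda_{2r}.
\]
Its specialization at a weight $w$ computes $\HF(L,w)$. The spectral sequence of the filtration by Maslov index has first page $H^*(L;\C)\otimes\Lambda$. From that page on it is independent of auxiliary choices, and it is natural under symplectomorphisms of $X$ preserving $L$, its orientation and its spin structure.

\item[(A2)] (Closed--open map \cite{bc2,sheridan,smith}.) If $w$ lies over $q$, there is a unital ring homomorphism $\CO:\QH(X;q)\to\HF(L,w)$. In the pearl complex it is the restriction map $H^*(X)\to H^*(L)$ plus terms from disks of positive Maslov index. A disk of index $2r$ lowers the Morse degree by $2r$.

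\item[(A3)] (Divisor formula \cite{auroux,sheridan,smith}.) For $\beta$ of Maslov index $2$, the count $n_\beta$ of disks through a generic point of $L$ is independent of the compatible almost complex structure. It is natural in the same sense as in (A1), and it vanishes if $\beta$ has no holomorphic representative for some compatible almost complex structure. If $D\subset X$ is a smooth complex hypersurface disjoint from $L$, then
\[
\CO(\mathrm{PD}[D])=\sum_\beta(\beta\cdot D)\,n_\beta\,w(\beta)\cdot1.
\]
Moreover $\CO(c_1)=m_0\cdot1$, where $m_0=\sum_\beta n_\beta w(\beta)$ is the {\bf disk potential}.

\item[(A4)] (K\"unneth formula \cite{zapolsky}.) For the product weight on $L\times L'\subset X\times X'$, split Floer data give an isomorphism
\[
\HF(L\times L',w\otimes w')\cong\HF(L,w)\otimes\HF(L',w')
\]
which takes $\CO(c\otimes c')$ to $\CO(c)\otimes\CO(c')$.

\item[(A5)] (Duality \cite[\S2]{sheridan}, \cite{bc1}.) There is a perfect pairing on $\HF(L,w)$ and an open--closed map $\OC:\HF(L,w)\to\QH(X;q)$ such that
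\[
\int_X\OC(y)\,c=\pm\langle y,\CO(c)\rangle
\]
for homogeneous $y$ and all $c\in\QH(X;q)$.
\end{itemize}

\subsection{Pairs of Lagrangians}

Suppose that $(L_0,w_0)$ and $(L_1,w_1)$ lie over the same $q$ and have the same disk potential. Then $\HF(L_0,L_1)$ and $\HF(L_1,L_0)$ are defined, and they are dual to each other.

\begin{itemize}
\item[(A6)] (Cardy relation \cite{abouzaid}, \cite[\S2]{sheridan}.) The image of $\CO_1\circ\OC_0$ is contained in the image of the product
\[
\HF(L_0,L_1)\otimes\HF(L_1,L_0)\longrightarrow\HF(L_1,w_1).
\]
The latter image is a two-sided ideal, by associativity.

\item[(A7)] (Invariance and clean intersections \cite{sheridan,pozniak,schmaeschke}.) The group $\HF(L_0,L_1)$ is invariant under Hamiltonian isotopy of either Lagrangian. If the intersection is clean, with components $C_1,\dots,C_N$, then
\[
\dim\HF(L_0,L_1)\leq\sum_{i=1}^N\dim H^*(C_i;\mathcal E_i)
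\]
for some complex local systems $\mathcal E_i$ of rank one. This includes empty and transverse intersections.
\end{itemize}

For Theorem \ref{thm:main}, the only consequence of (A6) that matters is that $\CO_1\circ\OC_0=0$ when $L_0$ and $L_1$ are disjoint; compare \cite{bc1}. The resulting intersection criterion is also proved for arbitrary bulk deformations, by means of spectral invariants, in \cite{fooo}.

\end{document}
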